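\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newcommand\E{\mathbb E}
\newcommand\Z{\mathbb Z}
\newcommand\LL{\mathbb L}
\newcommand\cE{\mathcal E}
\newcommand\cC{\mathcal C}
\newcommand\cZ{\mathcal Z}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\dist{dist}

\begin{document}

\title[Logarithmic terms in the Shannon entropy]{Universality of logarithmic terms in the Shannon entropy of the six-vertex model and the XXZ chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the logarithmic term in the Shannon entropy of the six-vertex model with weights $a=b=1$ and $1\le c\le2$ along segments and polygons. For the XXZ ring with $-\frac12\le\Delta\le1$, which includes the Heisenberg antiferromagnet, the Shannon mutual information of complementary arcs is $\frac14+o(1)$ times the logarithm of the chord length. This is the coefficient conjectured by Alcaraz and Rajabpour. For the quantum six-vertex state, every right-angled corner contributes $-(\frac1{36}+o(1))\log\ell$ to the entanglement entropy, as predicted by Fradkin and Moore. The main step is to show that the mutual information between disjoint regions of the lattice converges to that of the Gaussian free field.
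\end{abstract}

\maketitle

\section{Introduction}

\subsection{General context}
The six-vertex model, proposed by Pauling to explain the residual entropy of ice and solved by Lieb, is the classical counterpart of the XXZ spin chain (see \cite{Bax}). The Hamiltonian of this chain is
\[
\sum_{j\in\Z/L\Z}\big(S^x_jS^x_{j+1}+S^y_jS^y_{j+1}+\Delta S^z_jS^z_{j+1}\big).
\]
For even $L$ and $\Delta>-1$ it has a unique ground state \cite{AL}. Measuring all the $S^z_j$ in this state produces a random sequence of signs. Let $I(\ell,L)$ be the mutual information between $\ell$ consecutive signs and the other $L-\ell$. Alcaraz and Rajabpour \cite{AR} conjectured that a critical chain of central charge $\mathsf c$ satisfies
\begin{equation}\label{eq:AR}
I(\ell,L)=\frac{\mathsf c}{4}\log\Big(\frac L\pi\sin\frac{\pi\ell}L\Big)+O(1).
\end{equation}
The XXZ chain, for which $\mathsf c=1$, was one of their examples.

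An earlier prediction concerns two-dimensional quantum states of Rokhsar--Kivelson type, whose amplitudes are the square roots of critical Boltzmann weights \cite{AFF}. Fradkin and Moore \cite{FM} argued that the entanglement entropy of a polygon of size $\ell$ has a universal correction of order $\log\ell$, given by the Cardy--Peschel corner formula \cite{CP}. For a rectangle the correction is $-\frac{\mathsf c}9\log\ell$. St\'ephan, Furukawa, Misguich and Pasquier \cite{SFMP} identified this entanglement entropy with the Shannon entropy of the classical configuration along the boundary, so the two predictions are about the same kind of quantity.

For models described by a free boson, both are supported by replica computations and by numerics \cite{ZBM,Ste}. They are not formal consequences of conformal invariance. The entropy is an extensive, nonlinear function of the microscopic law, and a scaling limit only controls averaged observables. For the Ising chain, St\'ephan \cite{Ste} in fact found numerically that $\mathsf c=\frac12$ must be replaced by $0.480\ldots$ in \eqref{eq:AR}; see \cite{KMV,Raj} for recent work on that case. To our knowledge, neither coefficient had been established for an interacting lattice model. We prove both for the six-vertex model.

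\subsection{The six-vertex model and its scaling limit}
A \emph{height function} is a map $h:\Z^2\to\Z$ that is even on even sites and changes by $\pm1$ along every edge. Its weight is $c^n$, where $n$ is the number of unit squares on which $h$ is constant along both diagonals. The increments of $h$ are the arrows of the six-vertex model with weights $(1,1,c)$ on the dual lattice. For a union of edges $F$, we write $a_F$ for the family of increments along $F$. Throughout,
\[
1\le c\le2,\qquad \Delta=c^2/2-1\in[-\tfrac12,1].
\]
Consider the model on the infinite cylinder of even circumference $L$, with as many up as down arrows in each row. Its transfer matrix has the XXZ ground state as Perron--Frobenius vector, up to signs \cite{DGHMT}. The increments along a row therefore have the law of the measured signs. As $L\to\infty$, these measures converge to the plane measure $\mu$, which is the limit of balanced tori.

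We rely on two results about the model. The first is a circuit estimate.

\begin{theo}[Duminil-Copin--Karrila--Manolescu--Oulamara {\cite[Theorem 1.4]{DKMO}}]\label{thm:circuit}
For all $k,K>0$ there is $p>0$ such that the following holds for large $n$. In any domain containing $(-2n,2n)^2$, with boundary values bounded by $K$ in absolute value, the probability that $(-2n,2n)^2$ contains a circuit surrounding $(-n,n)^2$ on which $h\ge k$ is at least $p$.
\end{theo}

For the second, rescale the lattice by $\delta$, extend $h$ as a piecewise constant function, and write $\langle h,\varphi\rangle=\int h\varphi$. Set $\beta=1/\arcsin(c/2)$. By a \emph{free field} we always mean the Gaussian free field with covariance $\beta(-\nabla^2)^{-1}$.

\begin{theo}[Duminil-Copin--Kozlowski--Lammers--Manolescu \cite{DKLM}; OpenAI \cite{OAI}]\label{thm:plane}
Under $\mu$, the variables $\langle h,\varphi\rangle$, for $\varphi\in C_c^\infty$ of zero integral, converge jointly in law as $\delta\to0$ to those of the whole-plane free field.
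\end{theo}

The range $\sqrt3\le c\le2$, that is $\frac12\le\Delta\le1$, is treated in \cite{DKLM}. The preprint \cite{OAI} covers $0<c\le2$, and we need it only for $c<\sqrt3$.

\subsection{Main results}
We write $H$ for Shannon entropy and $I$ for mutual information, with natural logarithms.

\begin{theo}\label{thm:chain}
Let $-\frac12\le\Delta\le1$. As $\min(\ell,L-\ell)\to\infty$ with $L$ even,
\[
I(\ell,L)=\Big(\frac14+o(1)\Big)\log\Big(\frac L\pi\sin\frac{\pi\ell}L\Big).
\]
\end{theo}

\begin{theo}\label{thm:corner}
Let $1\le c\le2$. There is $s=s(c)$ such that, under $\mu$, the increments along a lattice segment of length $\ell$ have entropy $s\ell+(\frac18+o(1))\log\ell$. If $P$ is a simple polygon of $\Z^2$ with $m$ corners and perimeter $|\partial P|$, then
\[
H(a_{\partial(\ell P)})=s\,\ell\,|\partial P|-\Big(\frac m{36}+o(1)\Big)\log\ell .
\]
\end{theo}

Attach to each unit square a copy of $\mathbb C^6$ spanned by the six vertex types. Given $a_{\partial(\ell P)}$, the two sides of the polygon are independent, and each side determines $a_{\partial(\ell P)}$. Hence $H(a_{\partial(\ell P)})$ is the entanglement entropy of $\ell P$ in the quantum six-vertex state, as in \cite{SFMP}. For $m=4$ we obtain the Fradkin--Moore value $-\frac19$. Both theorems identify the logarithmic coefficient only: we do not prove that the remainders are bounded.

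The proofs rest on a third result. Let $\mathfrak m_D(K_1,K_2)$ be the Brownian loop measure \cite{LW} of the loops in $D$ that meet both $K_1$ and $K_2$. Flat domains, which carry zero boundary values, are defined in Section~\ref{sec:perco}.

\begin{theo}\label{thm:loops}
Let $1\le c\le2$. Let $D$ be a smooth Jordan domain, approximated by flat domains $D_\delta$ whose complements converge in the Hausdorff sense. Let $K_1,K_2\subset D$ be disjoint closed Jordan domains with piecewise smooth boundaries. Then the height function in $D_\delta$ satisfies
\[
I(h|_{K_1};h|_{K_2})\underset{\delta\to0}{\longrightarrow}\tfrac12\,\mathfrak m_D(K_1,K_2).
\]
\end{theo}

\subsection{New ingredients and strategy of the proof}
Mutual information is lower semicontinuous, so the lower bounds follow rather directly from Theorem~\ref{thm:plane}. The upper bounds face two obstacles.

First, distant regions could share information through observables that are invisible in the limiting field. This would happen, for instance, if an independent critical model were added to the system. We show that it does not happen here: \emph{arbitrary} bounded observables of disjoint regions become independent given the free field, and each depends on the field only locally. Locality is obtained in Section~\ref{sec:markov} from reflection positivity and an analytic continuation of Reeh--Schlieder type. Independence is obtained in Section~\ref{sec:factor} by enclosing the two regions in different level loops, which become functions of the field.

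This part is closest to the work of Averous, Duminil-Copin, He, Lammers and Manolescu. They used reflection positivity to pass from the plane to simply connected domains \cite{ADHLM1}, and identified level loops with a two-valued set when $c=2$ \cite{ADHLM2}; see also \cite{DLQ}. We need a Markov property with an arbitrary observable inserted, and therefore give a full proof.

Second, the regions in Theorems~\ref{thm:chain} and~\ref{thm:corner} touch, so that about $\log\ell$ scales contribute. Consecutive scales share a diverging amount of information. In Section~\ref{sec:conclusion} we separate them by deleting small gaps. The gaps are chosen at random, among those whose deletion costs a bounded amount of information.

\section{Notation and a short introduction to the percolation representation}\label{sec:perco}

The representation below is that of Lis \cite{Lis} and Glazman--Lammers \cite{GL}. The lemmas of Sections~\ref{sub:spins} and~\ref{sub:cross} are variants of standard facts from these papers and \cite{DKLM}, which we prove in the generality needed later. The constants $C,p,r_0>0$ and $b\in(0,\frac12)$ depend only on $c$ unless otherwise stated. Distances are in lattice units in this section.

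\subsection{Spins, edges and monotonicity}\label{sub:spins}
Let $\LL$ be the lattice of even sites, joined along diagonals. Its faces are identified with the odd sites. Put $\sigma_v=+$ if $h(v)\in\{0,1\}$ modulo $4$, and $\sigma_v=-$ otherwise. For neighbours $u$ even and $v$ odd, $h(v)-h(u)=\sigma_u\sigma_v$.

Each edge $e$ of $\LL$ is declared open or closed. An open edge has weight $1$ and requires the spins at its ends to agree. A closed edge requires the spins of its two adjacent faces to agree. Its weight is $c-1$ if the spins at its ends also agree, and $1$ otherwise. Summing over the state of $e$ gives back the six-vertex weight. We write $\omega$ for the set of open edges, $\omega^\pm$ for the open edges of spin $\pm$, and
\[
\Sigma=(\sigma,\omega),\qquad \Xi=(\sigma|_{\LL},\omega).
\]
Restrictions to the closed faces meeting a set $K$ are denoted by $\Sigma_K$ and $\Xi_K$. A \emph{dual path} is a path of faces that crosses only closed edges. Given $\Xi$, the odd spins are independent fair \emph{coins}, one per dual cluster.

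A \emph{flat domain} $O$ is the inside of a simple circuit of $\LL$. Under the measure $\mu_O$, the edges on and outside this circuit belong to $\omega^+$, and we set $h=0$ there. We also use \emph{flat cylinders}, bounded by two $\omega^+$-circuits. By the Perron--Frobenius theorem, their measures converge to the cylinder measure of the introduction as the length tends to infinity. Apart from the description of generations and Lemma~\ref{lem:cov}, this section applies equally to flat cylinders, all discs being assumed embedded.

The weights give two Markov properties. The two sides of a circuit of $\Z^2$ are independent given the spins on it. Likewise, a set of faces bounded by open edges is independent of its complement, given these edges and their spins.

A \emph{boundary condition} $\xi$ prescribes $\Xi$ on a subgraph $G$ of $\LL$. The measure $\mu^\xi$ is obtained by fixing these variables and omitting any factors $c-1$ on $G$. We order configurations by declaring $\sigma|_\LL$ and $\omega^+$ increasing, and $\omega^-$ decreasing.

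\begin{lemma}\label{lem:mono}
Under $\mu^\xi$, the law of $\Xi$ is positively associated and stochastically increasing in $\xi$.
\end{lemma}

\begin{proof}
By Euler's formula, summing over the coins gives a factor proportional to $2^{k(\omega)+|\omega|}$, where $k(\omega)$ counts open clusters. Write $2^{k(\omega)}$ as a sum over auxiliary signs $\eta$ that are constant on open clusters. Summing over the state of an edge $uv\notin G$ now gives $c+\eta_u\eta_v$ if $\sigma_u=\sigma_v$, and $1$ otherwise. Given the other even spins, the odds of $\sigma_v=+$ at a vertex $v\notin G$ are thus
\[
\Big\langle\prod_{u\sim v,\ \sigma_u=+}(c+\eta_u\eta_v)\Big\rangle_+\Big/\Big\langle\prod_{u\sim v,\ \sigma_u=-}(c+\eta_u\eta_v)\Big\rangle_- .
\]
Here $\eta_v$ is a free sign, and $\langle\cdot\rangle_\pm$ is a ferromagnetic Ising model on the other vertices of spin $\pm$, with infinite couplings on the open edges of $\xi$. By Griffiths' inequalities, these odds increase with $\xi$ and with the other spins. Holley's criterion gives the claim for $\sigma|_\LL$. Given these spins, $\omega^+$ and $\omega^-$ are independent FK-Ising configurations on the two induced graphs. They are positively associated, and monotone in the graphs and their wirings.
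\end{proof}

\begin{lemma}\label{lem:couple}
Let $F$ be a set of faces, and let $\xi\le\xi'$ agree outside the closure of $F$. There is a coupling of $\mu^\xi$ and $\mu^{\xi'}$ in which $\Sigma=\Sigma'$ outside the faces reachable from $F$ without crossing $\omega^+$. There is another in which this holds with $\omega'^-$ in place of $\omega^+$.
\end{lemma}

\begin{proof}
Explore the reachable faces, revealing vertices before edges. By Lemma~\ref{lem:mono}, the two configurations can be kept ordered. At the end, the edges bounding the explored set are open and have the same spin in both. The conditional laws of the rest, coins included, therefore agree.
\end{proof}

\subsection{Crossing estimates}\label{sub:cross}
In a flat domain, let $A$ be the union of the exterior and of the closed faces reachable from it without crossing $\omega^-$. Then $|h|\le2$ on $A$. The components of $A^c$ are flat domains with boundary height $\pm2$ and reversed spins. They are conditionally independent given the exploration of $A$. We call them the domains of the \emph{first generation}, and define later generations by iteration. Outside the domains of generation $n$ we have $|h|\le2n$.

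Let $Z^\pm(F,F')$ be the event that every path of faces from $F$ to $F'$ crosses $\omega^\pm$. In a flat domain, a circuit with $h\ge3$ cannot be crossed by $A$, so it is surrounded by an $\omega^-$-circuit. Apply Theorem~\ref{thm:circuit} in small diamond-shaped flat domains, after conditioning on the odd heights next to their boundary. Lemma~\ref{lem:mono}, spin reversal and a covering argument then give
\begin{equation}\label{eq:rsw}
\mu^\xi\big(Z^\pm(B,(2B)^c)\big)\ge p
\end{equation}
for every disc $B$ of radius at least $r_0$ such that $2B$ lies in the domain and avoids $G$. For the sign $+$, the disc may leave the domain, by monotonicity. Successive conditioning yields
\begin{equation}\label{eq:poly}
\mu^\xi\big(Z^\pm(B(x,r),B(x,R)^c)\big)\ge1-C(r/R)^b
\end{equation}
under the same conditions on the annulus. By Lemma~\ref{lem:couple}, if $O$ and $O'$ both contain $B(x,R)$, then
\begin{equation}\label{eq:tv}
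\|\mu_O-\mu_{O'}\|_{\mathrm{TV}}\le C(r/R)^b\quad\text{for the laws of }\Sigma_{B(x,r)} .
\end{equation}
In particular, flat domains and flat cylinders have a common infinite-volume limit. Its increments have law $\mu$, and we keep this notation for it.

For a disc $B$ with $10B$ in the domain, let $N_B$ be the number of dual clusters of the configuration restricted to $4B$ that join $B$ to $\partial(2B)$.

\begin{lemma}\label{lem:N}
The variables $N_B$ have uniformly exponential tails.
\end{lemma}

\begin{proof}
Each such cluster crosses one of boundedly many rectangles of $\LL$ contained in $4B$. It suffices to count the dual clusters crossing one rectangle $Q$ from bottom to top. They alternate with open crossing clusters, so it suffices to count those of $\omega^+$, the case of $\omega^-$ being the same.

Explore them from the left. Let $\gamma$ be the leftmost crossing of the $k$th one, and let $Q'$ be the concentric rectangle of the same height and three times the width. Condition on $\Xi$ outside the part of $Q'$ to the right of $\gamma$. Lower this boundary condition as far as possible, keeping only the inner vertices and edges of $\gamma$ in $\omega^+$. The resulting law depends only on the boundary spins and their wirings. It is therefore unchanged if the interior of $Q'$ to the left of $\gamma$ is made entirely plus. Hence it dominates the flat measure on $Q'$ with spin $-$. By \eqref{eq:rsw}, with probability bounded below, $\omega^+$ joins $\gamma$ to the right side of $Q$ within $Q$. In that case there is no further crossing cluster.
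\end{proof}

\begin{lemma}\label{lem:cov}
In a flat domain $O$,
\begin{align*}
|\E[h(x)h(y)]|&\le C\Big(\frac{1+\dist(x,O^c)}{1+|x-y|}\Big)^b,\\
|\E[(h(x)-h(x'))(h(y)-h(y'))]|&\le C\Big(\frac{1+|x-x'|}{1+\dist(\{x,x'\},\{y,y'\})}\Big)^b .
\end{align*}
\end{lemma}

\begin{proof}
Given $\Xi$, the increments are linear in the coins, so $h=\sum_\cC\sigma_\cC h_\cC$, where $\cC$ runs over the dual clusters. The function $h_\cC$ vanishes on $\partial O$, is constant on $\cC$, and changes only along edges touching $\cC$. Thus $|h_\cC|\le2$. Moreover, $h_\cC(x)=0$ unless $\cC$ \emph{encloses} $x$, meaning that it meets every path from $x$ to $\partial O$. Both covariances are therefore controlled by the mean number of clusters that enclose a given point $u$, come within distance $a$ of it, and have diameter at least $d$. Here $a$ and $d$ are comparable to the numerator and the denominator in the statement.

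Let $n_k$ count the clusters enclosing $u$ at distance in $(2^k,2^{k+1}]$ from it. Discover them from the outside. Each leaves a flat domain around $u$. Apply \eqref{eq:rsw}, with the sign of this domain, along the segment from $u$ to the nearest boundary point. With probability bounded below, no further cluster contributes to $n_k$. So $n_k$ has exponential tails. By \eqref{eq:poly}, a dual path joins $B(u,2^{k+1})$ to distance $d/2$ with probability at most $C(2^k/d)^b$. Now use Cauchy--Schwarz, decrease $b$, and sum over $2^k\le a$.
\end{proof}

\subsection{Two mixing estimates}
We write $p(\cdot)$ for probability mass functions and
\[
\iota(U;V)=\log\frac{p(U,V)}{p(U)p(V)}
\]
for the information density, with the analogous conditional notation. Thus $I=\E\iota$ and $\E\iota^+\le I+1$. A \emph{remainder} is a variable $\cE$ with $\E e^{\cE/C}\le1$. Sums of boundedly many remainders are remainders. There are two basic examples, both checked by writing out the expectation:
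\begin{itemize}
\item $\log(q(U)/p(U))$, for any sub-probability $q$;
\item $\iota(U';V')-\iota(U;V)$, if $U'$ and $V'$ are obtained from $U$ and $V$ through independent Markov kernels.
\end{itemize}
The same holds conditionally, and for more than two variables.

Let $K_1$ be compact and $K_2$ closed, with $K_2^c$ bounded and contained in the domain. Put
\[
d=\dist(\cdot,K_1)+\dist(\cdot,K_2),\qquad t=\dist(\cdot,K_1)/d,
\]
and assume $d\ge4000r_0$. A disc is \emph{standard} if it has radius $2^j$ and centre in $2^j\Z^2$. Let $\mathcal B$ be the family of standard discs that meet $\{\frac16\le t\le\frac56\}$ and whose radius lies between $d/4000$ and $d/1000$, with $d$ evaluated at the centre.

\begin{lemma}\label{lem:info}
There is a remainder $\cE$ such that
\[
\iota(\Sigma_{K_1};\Sigma_{K_2})\le C\sum_{B\in\mathcal B}(1+N_B)+\cE .
\]
\end{lemma}

\begin{proof}
Let $F_1=\{t\le\frac13\}$ and $F_2=\{t\ge\frac23\}$. Apply \eqref{eq:rsw} and positive association to the discs meeting $\{t=\frac12\}$. Given any values $\xi_1,\xi_2$ of $\Xi_{F_1},\Xi_{F_2}$, the event $Z^+(F_1,F_2)$ has probability at least $e^{-C|\mathcal B|}$. Let $q$ be the law of $\Xi_{F_2}$ when $F_1$ is entirely plus and open. Lemma~\ref{lem:couple} gives $\mu^{\xi_1}(\xi_2,Z^+)\le q(\xi_2)$, whence
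\[
p(\xi_1,\xi_2)\le e^{C|\mathcal B|}p(\xi_1)q(\xi_2).
\]
Let $\zeta_j$ list the coins of the $n_j$ dual clusters of $\Xi_{F_j}$ that join $K_j$ to $\partial F_j$. These cross $\{t=\frac16\}$ or $\{t=\frac56\}$, so $n_1+n_2\le\sum_BN_B$. The joint mass function of the pairs $(\Xi_{F_j},\zeta_j)$ is at most $e^{C|\mathcal B|}2^{n_1+n_2}$ times the product of the probabilities $2^{-n_1}p(\xi_1)$ and $2^{-n_2}q(\xi_2)$. Finally, $\Sigma_{K_j}$ is obtained from $(\Xi_{F_j},\zeta_j)$ by tossing independent coins.
\end{proof}

The second estimate allows conditioning on an arbitrary subgraph $G$. Let $\tau$ consist of $\Xi_G$, and possibly of the coins of some dual clusters that are completely determined by $\Xi_G$.

\begin{lemma}\label{lem:cond}
Let $B(x,R)$ lie in the domain and $r<R$. There is an increasing event $Z$, determined in the annulus $B(x,R)\setminus B(x,r)$, whose probability is at least $1-C(r/R)^b$ under any boundary condition outside the annulus, and such that the following holds. Given $\tau$, the law of $(\Sigma_{B(x,r)},\Sigma_{B(x,R)^c})$ is within total variation distance $\mathbb P(Z^c\mid\tau)$ of a product measure.
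\end{lemma}

\begin{proof}
Let $B'=B(x,\sqrt{rR})$ and $Z=Z_1\cap Z_2$, where $Z_1=Z^+(B(x,r),B'^c)$ and $Z_2=Z^+(B',B(x,R)^c)$. On $Z_1$, the dual clusters meeting $B(x,r)$ are determined by $\Xi_{B'}$. The two variables are then independent given $(\tau,\Xi_{B'})$. Now raise $\Xi_{B'}$ to the largest configuration compatible with $\tau$. By Lemma~\ref{lem:couple}, this changes the conditional law of $\Sigma_{B(x,R)^c}$ by at most $\mathbb P(Z_2^c\mid\tau,\Xi_{B'})$. The new law depends only on $\tau$.
\end{proof}

\section{A Markov property in the presence of arbitrary observables}\label{sec:markov}

In this section and the next, the lattice has mesh $\delta\to0$. Let $O_\delta$ be uniformly bounded disjoint unions of flat domains, carrying independent height functions. Let $U$ be an open set whose compact subsets eventually lie in $O_\delta$.

\begin{prop}\label{prop:markov}
Let $g_\delta$ be uniformly bounded functions of $(h,\omega)$ outside $U$. For $f\in C_c^\infty(U)$ and $\varphi\in C_c^\infty(\mathbb C)$, put $\lambda=\exp(-\beta\langle f,\varphi\rangle-\frac\beta2\|\nabla f\|_2^2)$. Then
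\[
\E\Big[g_\delta\big(e^{i\langle h,\varphi-\nabla^2f\rangle}-\lambda e^{i\langle h,\varphi\rangle}\big)\Big]\longrightarrow0 .
\]
\end{prop}

\begin{proof}
\textbf{Step 0: Reduction to a square.}
If the claim holds for $f_1$ and $f_2$ and all $\varphi$, then it holds for $f_1+f_2$. By a partition of unity, we may assume that $f$ is supported in the interior of a square $S$ with $2S\subset U$. Choose coordinates so that $S=[-1,1]^2$, and fix a small $\theta>0$.

We can write $\varphi=\varphi_1+\varphi_2+\psi$ with the following properties. The function $\varphi_1$ has zero integral, is supported inside $S$, and equals $\varphi$ on the support of $f$. The function $\varphi_2$ is supported outside $(1+\theta)S$. Finally, $\limsup_\delta\E\langle h,\psi\rangle^2\to0$ as $\theta\to0$. Indeed, first cut $\varphi$ off within distance $O(\theta)$ of $\partial S$. Then correct the integral using two bumps concentrated along one side of $S$, one inside and one outside, which are translates of each other by $O(\theta)$. The two bounds of Lemma~\ref{lem:cov} control the two errors. Set
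\[
X=e^{i\langle h,\varphi_1-\nabla^2f\rangle}-\lambda e^{i\langle h,\varphi_1\rangle}.
\]
On each side of $S$, erect an outward isosceles triangle of height $\theta$, and let $Y$ be their union. Let $\Pi$ be a lattice circuit following the octagon through the corners of $S$ and the midpoints of the four altitudes. By the Markov property, it suffices to prove
\begin{equation}\label{eq:null}
\E\big|\E[X\mid\sigma_\Pi]\big|\longrightarrow0 .
\end{equation}
We prove this first under $\mu$.

\textbf{Step 1: Observables in a half-plane.}
The measure $\mu$ is reflection positive across horizontal and vertical lattice lines, by the Markov property in symmetric flat domains. It is also reflection positive across the diagonal lines of $\LL$. For these, condition on $\Xi$ along the line and on the common spin across each of its closed edges. We call lines in these four directions \emph{mirrors}.

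For the free field, $X$ is orthogonal to $e^{i\langle h,\psi\rangle}$ whenever $\langle f,\psi\rangle=0$. Suppose that the support of $X$ lies strictly on one side of a mirror, with reflection $\Theta$. Theorem~\ref{thm:plane} gives $\mu[X\,\Theta\overline X]\to0$. By Cauchy--Schwarz, $\mu[Xg]\to0$ for all uniformly bounded observables $g$ of the other side.

\textbf{Step 2: Observables in four separated pieces.}
Remove from $Y$ the discs of radius $\eps$ around the corners of $S$. This leaves four pieces $P_1,\dots,P_4$. We claim that
\begin{equation}\label{eq:four}
\mu[Xg_1g_2g_3g_4]\longrightarrow0
\end{equation}
for all uniformly bounded sequences of observables $g_j$ of sufficiently small neighbourhoods of the $P_j$.

Suppose that a mirror strictly separates one piece from the others and from the support of $X$. Let $e\in\{0,\pm1\}^2$ be the normal pointing to that piece. By reflection positivity, translation by $4\delta e$ acts as a positive contraction on the Osterwalder--Schrader space. If the observable is translated by $(t-t_0)e$, for a small $t_0>0$, the expectation therefore takes the form $\int_{[0,1]}s^{t/4\delta}\,d\nu_\delta(s)$ for $t,t_0\in4\delta\mathbb N$. The measures $\nu_\delta$ have bounded total variation. These functions of $t$ are holomorphic and uniformly bounded on $\{\operatorname{Re}t>0\}$. By Vitali's theorem, it suffices to prove \eqref{eq:four} after moving the piece by any sufficiently large fixed distance in direction $e$.

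A piece that has been moved far enough in direction $e$ is also separated from the rest by mirrors whose normals make an angle $\pi/4$ with $e$. So we may move the left piece west and then north-west. Next, move the right piece east and then north-east. Finally, move the bottom piece south, south-east, east and north-east. All four pieces now lie above a horizontal line, with the support of $X$ below it. Step~1 gives \eqref{eq:four}.

Let $w_j$ denote the spins on a circuit closely surrounding $P_j$. For a value $a$ of $\Sigma_{P_j}$, let $\rho_a=p(a\mid w_j)/p(a)$. By the Markov property,
\[
\mu\big|\mu[X\mid\Sigma_{P_1},\dots,\Sigma_{P_4}]\big|=\sum_{a_1,\dots,a_4}\prod_jp(a_j)\,\Big|\mu\Big[X\prod_j\rho_{a_j}\Big]\Big| .
\]
Truncating each $\rho_{a_j}$ at $M$ changes the right side by at most $C\sum_j\mu(\iota(\Sigma_{P_j};w_j)>\log M)$. By Lemma~\ref{lem:info}, this is small for large $M$, uniformly in $\delta$. The truncated sum tends to zero by \eqref{eq:four}, which holds for all sequences and hence uniformly. So the left side tends to zero.

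\textbf{Step 3: Filling in the corners.}
Let $\mathcal O=(\Xi_Y,\sigma_\Pi)$. We show that deleting from $\mathcal O$ the data within distance $\eps$ of a corner $x$ changes $\mu[X\mid\mathcal O]$ by an arbitrarily small amount in $L^1$, for small $\eps$ and then small $\delta$. The argument is the same if other corners have already been deleted. Together with Step~2, it proves \eqref{eq:null} under $\mu$. Only finitely many variables are involved, so we may work in a very large flat domain.

Take annuli $\mathcal A_j=B(x,M\rho_j)\setminus B(x,\rho_j)$, $j\le n$, where $\rho_{j+1}=\rho_j/(100M)$ and $B(x,M\rho_1)$ avoids the support of $X$. Let $\eps<\rho_n/2$. Let $H_j$ be the event that $\omega^+$ separates $\Pi\cap\mathcal A_j$ from the complement of its $\theta\rho_j/10$-neighbourhood. This neighbourhood lies in $Y$. The event $H_j$ is increasing, and by \eqref{eq:rsw} its probability given the earlier ones is at least some $p'=p'(M,\theta)>0$. Let $J$ be the first $j$ for which it occurs.

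Let $\tau$ consist of $\Xi_{Y\setminus B(x,\eps)}$ and of the coins of those dual clusters that it determines and that meet $\Pi\setminus B(x,\eps)$. Then $\tau$ determines $J$, and all of $\mathcal O$ in $\mathcal A_J$. If the two sides of $\mathcal A_J$ were independent given $\tau$, the data on the inner side would not affect the conditional expectation of $X$. By Lemma~\ref{lem:cond}, the $L^1$ error is therefore at most
\[
C\,\mathbb P(J>n)+C\sum_j\mathbb P(J=j,\,Z_j^c)\le C(1-p')^n+CM^{-b},
\]
where $Z_j$ is the event that the lemma attaches to $\mathcal A_j$. For the inequality, condition on $\Xi$ outside a slightly larger annulus, and use the positive association of $H_j$ and $Z_j$. Now choose $M$ large, and then $n$ large.

\textbf{Step 4: From the plane to the domain.}
The function $\E[X\mid\sigma_\Pi]$ is the same for all our measures. It remains to show that $\mu(E_\delta)\to0$ implies $\mu_{O_\delta}(E_\delta)\to0$ for events $E_\delta$ of the spins in $S'=\frac54S$. We may assume that $O_\delta$ is connected. Let $Z=Z^-(O_\delta^c,S')$. By Lemma~\ref{lem:couple},
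\[
\mu_{O_\delta}(E_\delta\cap Z)\le\mu(E_\delta).
\]
It therefore suffices to show that $1/\mu_{O_\delta}(Z\mid h|_{S'})$ is tight.

Cover $\partial(\frac32S)$ by finitely many small squares $Q_j$. Let $E_j$ be the event that $2Q_j$ contains a circuit around $Q_j$ with $h\ge3$. Then $\bigcap_jE_j\subset Z$. Let $E_j'$ be the event that $4Q_j$ contains a circuit around $3Q_j$ with $h\ge-K$. Heights are positively associated and monotone in their boundary values, whatever the conditioning set \cite[Section 2.2]{DKMO}. Condition on the outermost circuit realizing $E_j'$, lower its values to $\{-K,-K+1\}$, and apply Theorem~\ref{thm:circuit}. This gives
\[
\mu_{O_\delta}(Z\mid h|_{S'})\ge\prod_j\mu_{O_\delta}(E_j\mid h|_{S'})\ge\prod_jp_K\,\mu_{O_\delta}(E'_j\mid h|_{S'}).
\]
If $E_j'$ fails, then $4Q_j\setminus3Q_j$ is crossed by a path with $h<-K$, diagonal steps being allowed. This path lies in a domain of generation $\lfloor K/2\rfloor$. It is therefore surrounded by at least $K/2-2$ distinct dual clusters. The number of such clusters meeting $4Q_j$ is tight by Lemma~\ref{lem:N}. The others are counted by boundedly many of the variables $n_k$ in the proof of Lemma~\ref{lem:cov}. Hence $\mu_{O_\delta}(E_j')\to1$ as $K\to\infty$, uniformly in $\delta$, and tightness follows.
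\end{proof}

Taking $g_\delta=1$ identifies the limit in domains. We claim no novelty for this consequence (compare \cite{ADHLM1}), but we need it for possibly disconnected limits.

\begin{cor}\label{cor:domain}
Suppose that the sets $O_\delta^c$ are connected and converge to $O^c$ in the Hausdorff sense. Then $h$ converges in law in $H^{-2}$ to the zero-boundary free field in $O$.
\end{cor}

\begin{proof}
Lemma~\ref{lem:cov} gives tightness. It also shows that any subsequential limit $\Gamma$ satisfies
\begin{equation}\label{eq:var}
\E\langle\Gamma,\psi\rangle^2\le C\iint|\psi(x)\psi(y)|\Big(\frac{\dist(x,O^c)}{|x-y|}\Big)^bdx\,dy .
\end{equation}
Hence it suffices to consider $\varphi\in C_c^\infty(O)$. Exhaust the finitely many relevant components of $O$ by smooth simply connected domains, with union $O_n$ and Green operator $G_n$. Let $f_n$ be a fine mollification of $-G_n\varphi$. Up to a uniformly small error, $\varphi-\nabla^2f_n$ is the mollified balayage of $\varphi$ onto $\partial O_n$. By Beurling's estimate, this measure gives mass $O(r^{1/2})$ to discs of radius $r$. Since $b<\frac12$, \eqref{eq:var} gives $\langle\Gamma,\varphi-\nabla^2f_n\rangle\to0$ in $L^2$. Proposition~\ref{prop:markov} now yields $\E e^{i\langle\Gamma,\varphi\rangle}=\lim_n\exp(-\frac\beta2\langle\varphi,G_n\varphi\rangle)$.
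\end{proof}

\section{Factorization through the free field and proof of Theorem \ref{thm:loops}}\label{sec:factor}

\subsection{The limit of the generations}
We use the uniqueness of two-valued sets, in the following form.

\begin{theo}[Aru--Sep\'ulveda--Werner \cite{ASW}]\label{thm:tvs}
Let $\Gamma$ be a free field in a simply connected domain $O$. Let $A\supset O^c$ be a random closed connected set such that $A\cap O$ has zero area. Let $u$ be a random function equal to $2$ or $-2$ on each component of $A^c$. Suppose that, given $(A,u)$, the field $\Gamma-u$ is a zero-boundary free field in $A^c$. Then $(A,u)$ is almost surely a measurable function of $\Gamma$, and this function does not depend on the coupling.
\end{theo}

Let $O_\delta$ be uniformly bounded flat domains that converge to $O$ in the Carath\'eodory sense, as seen from a point $z$. Let $A_\delta$ be the set explored in the first generation, and let $u_\delta$ be the conditional mean of $h$ given this exploration. Then $|u_\delta|\le2$, and $u_\delta=\pm2$ on each component of $A_\delta^c$.

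Take a subsequential limit $(\Gamma,A,u)$ of $(h,A_\delta,u_\delta)$. By \eqref{eq:poly}, the set $A\cap O$ has zero area. Corollary~\ref{cor:domain}, applied conditionally on the exploration, shows that the restriction to $O$ satisfies the hypotheses of Theorem~\ref{thm:tvs}. This argument can be iterated.

Consequently, the domains $O_\delta^{(n)}$ of generation $n$ containing $z$ converge, with their boundary heights and jointly with $h$, to \emph{measurable functions of $\Gamma$}. The same holds jointly for several points $z$. Given these domains and heights, the fields inside the last ones are independent free fields plus constants. Also $O^{(n+1)}\ne O^{(n)}$ almost surely, since free fields in one domain with different constant boundary values have singular laws.

The next lemma shows that the microscopic shape of a boundary is forgotten. Fix a compact connected set $K\ni z$, and put
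\[
\chi_K(O)=\min(1,\dist(K,O^c)).
\]
This function is continuous for Carath\'eodory convergence.

\begin{lemma}\label{lem:forget}
Let $G_\delta$ be uniformly bounded functions of $(h,\omega)$ on $K$. Along a subsequence, there is a continuous function $\Lambda$ such that
\[
\mu_{O_\delta}\big[G_\delta\,\chi_K(O^{(1)}_\delta)\big]\longrightarrow\Lambda(O)
\]
for every uniformly bounded sequence of flat domains $O_\delta\to O$.
\end{lemma}

\begin{proof}
We show that two sequences $O_\delta$ and $O'_\delta$ with the same limit give asymptotically equal expectations. Diagonal extraction over a countable dense family of domains then gives the statement. The component of $z$ in $O_\delta\cap O_\delta'$ is flat and has the same limit, so we may assume $O'_\delta\subset O_\delta$.

Use the second coupling of Lemma~\ref{lem:couple}, starting from the exterior of $O'_\delta$. The boundary of $O_\delta'^{(1)}$ is then an $\omega^-$-circuit in both configurations, and $\Sigma=\Sigma'$ inside it. In particular $O_\delta'^{(1)}\subset O_\delta^{(1)}$. The two domains have the same limit law. Comparing conformal radii, their limits coincide almost surely. So the two values of $\chi_K$ differ by $o(1)$ in probability.

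It remains to match the heights on this circuit. In the primed configuration the height is $\pm2$. In the other it is congruent to $2$ modulo $4$. If it is not $\pm2$, its absolute value is at least $6$, which forces $O_\delta'^{(1)}\subset O_\delta^{(2)}$. This has probability $o(1)$, because $O^{(2)}\ne O^{(1)}$. Finally, reversing all coins outside the circuit reverses the sign of its height. We can therefore couple these coins so that the two signs agree. Then $(h,\omega)=(h',\omega')$ inside the circuit with probability $1-o(1)$.
\end{proof}

\subsection{Conditional independence given the field}
We work in the setting of Theorem~\ref{thm:loops}. Let $K_1^+,K_2^+\subset D$ be disjoint smooth closed Jordan neighbourhoods of $K_1,K_2$. Let $\mathcal F_j$ be generated by the free field $\Gamma$ in the interior of $K_j^+$. Let $Y_j$ be the restriction of $(h,\omega)$ to $K_j$.

\begin{prop}\label{prop:factor}
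Let $g_{j,\delta}$ be uniformly bounded functions of $Y_j$. Let $(\Gamma,g_1,g_2)$ be a subsequential limit in law of $(h,g_{1,\delta},g_{2,\delta})$. Then $\bar g_j=\E[g_j\mid\Gamma]$ is $\mathcal F_j$-measurable, and $\E[g_1g_2\mid\Gamma]=\bar g_1\bar g_2$.
\end{prop}

\begin{proof}
\textbf{Step 1: Locality.}
By Proposition~\ref{prop:markov}, the ratio $\E[g_1e^{i\langle\Gamma,\varphi\rangle}]/\E[e^{i\langle\Gamma,\varphi\rangle}]$ is unchanged when $\nabla^2f$ is added to $\varphi$, for $f\in C_c^\infty(D\setminus K_1)$. Hence $\bar g_1$ is measurable with respect to the orthogonal complement of the variables $\langle\Gamma,\nabla^2f\rangle$ in the Gaussian Hilbert space. This complement consists of pairings with distributions supported in $K_1$, so it is $\mathcal F_1$-measurable. The same argument applies to $g_2$ and to $g_1g_2$. In particular,
\[
\Psi=\E[g_1g_2\mid\Gamma]-\bar g_1\bar g_2
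\]
is measurable with respect to $\mathcal F_1\vee\mathcal F_2$.

\textbf{Step 2: Separation by level loops.}
Fix $z_j\in K_j$. Let $O_j$ be the first-generation domain of $z_j$, with boundary height $m_j$. Let $O_1'$ be the second-generation domain of $z_1$. Both on the lattice and in the limit, define
\[
W_2=\mathbf 1_{\{m_1=2,\ m_2=-2\}}\,\chi_{K_2^+}(O_2),\qquad W=W_2\,\chi_{K_1^+}(O_1').
\]
In the limit these are functions of $\Gamma$. On the lattice, $W_2>0$ implies that $K_2^+$ lies outside $O_1$.

Let $\Phi_j$ be a bounded continuous function of finitely many smooth averages of the field in $K_j^+$. Condition on the configuration outside $O_1$, and apply Lemma~\ref{lem:forget} to $g_{1,\delta}\Phi_1$, with heights shifted by $2$. In the limit,
\[
\E[g_1\Phi_1\,g_2\Phi_2\,W]=\E[\Lambda(O_1)\,g_2\Phi_2\,W_2]=\E[\Lambda(O_1)\,\bar g_2\Phi_2\,W_2].
\]
The first equality also holds with $g_2=1$ and the same $\Lambda$. It then extends to all bounded $\mathcal F_2$-measurable $\Phi_2$. Applying it to $\bar g_2\Phi_2$ shows that the right side equals $\E[\bar g_1\Phi_1\bar g_2\Phi_2W]$. Thus $\E[\Psi\Phi_1\Phi_2W]=0$ for all $\Phi_1,\Phi_2$. By Step~1,
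\[
\Psi\cdot\E[W\mid\mathcal F_1\vee\mathcal F_2]=0 .
\]

\textbf{Step 3: Positivity of the weight.}
By \eqref{eq:rsw}, the following events occur together with probability bounded below:
\begin{itemize}
\item an $\omega^+$-path separates $K_1^+$ from $K_2^+$, joining two boundary points;
\item on each side of this path, an $\omega^-$-circuit surrounds a neighbourhood of $K_j^+$;
\item inside the first of these circuits, an $\omega^+$-circuit surrounds a neighbourhood of $K_1^+$.
\end{itemize}
The height $m_j$ is twice the coin of the dual cluster adjacent to $O_j$ from outside. On the above event these two clusters are distinct. Hence $\E W>0$.

Now condition on the limiting domains and heights, with $W>0$. The fields in $O_1'$ and $O_2$ are independent free fields plus constants. By local absolute continuity of the free field, their joint law on $K_1^+\cup K_2^+$ is equivalent to the unconditioned law. So $\E[W\mid\mathcal F_1\vee\mathcal F_2]>0$ almost surely, and $\Psi=0$.
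\end{proof}

\subsection{From factorization to mutual information}

\begin{proof}[Proof of Theorem~\ref{thm:loops}]
We prove the upper bound for $I(Y_1;Y_2)$, which is the form needed below.

The mutual information of two Gaussian subspaces with projections $\pi_1,\pi_2$ is $-\frac12\log\det(1-\pi_1\pi_2)$. For the free field on two disjoint smooth regions, these projections are given by harmonic measure, and the determinant is computed by the loop measure \cite[Section 2]{Dub}. Thus
\[
I(\mathcal F_1;\mathcal F_2)=\tfrac12\mathfrak m_D(K_1^+,K_2^+).
\]
The loop mass is continuous under approximation of the $K_j$ from inside and from outside. The lower bound therefore follows from Corollary~\ref{cor:domain} and lower semicontinuity.

Let $\rho(y_1,y_2)=p(y_1,y_2)/(p(y_1)p(y_2))$. Let $w$ denote the heights on a circuit separating $K_1$ from $K_2$, at positive distance from both. The positive parts of $\iota(Y_1;Y_2)$ and $\iota(Y_j;w)$ are bounded in $L^2$. Indeed, $Y_j$ is determined by $\Sigma_{K_j}$ and the integer part $n_j$ of a smooth average of $h$ in $K_j$. The latter is bounded in $L^2$ by Lemma~\ref{lem:cov}. Including $n_j$ adds at most $-\log p(n_j\mid\Sigma_{K_j})$ to an information density, which is at most $2\log(2+|n_j|)+C$ plus a remainder. It remains to apply Lemma~\ref{lem:info} to $K_j$ and the complement of a neighbourhood of it.

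By the Markov property,
\[
\rho(y_1,y_2)=\sum_wp(w)\,\rho(y_1,w)\,\rho(w,y_2).
\]
Truncating both factors at a large $M$ causes a uniformly small error in $L^1$ of the product measure. Replacing the average over $w$ by an average over $n$ independent samples causes a mean error at most $M^2/\sqrt n$. Fix a good sample and discretize the resulting $2n$ bounded functions.

For each $\eta>0$, we obtain functions $U_j$ of $Y_j$, with a number of values independent of $\delta$, such that $\rho$ is $\eta$-close in $L^1$ to a function of $(U_1,U_2)$. It is then $2\eta$-close to the density of $(U_1,U_2)$. Since $\rho\log\rho$ is uniformly integrable,
\[
I(Y_1;Y_2)\le I(U_1;U_2)+o_\eta(1),
\]
uniformly in $\delta$. Apply Proposition~\ref{prop:factor} to the indicators of the values of $U_1$ and $U_2$. Any limit law of $(U_1,U_2)$ is obtained from $\mathcal F_1$ and $\mathcal F_2$ through independent Markov kernels. So its mutual information is at most $I(\mathcal F_1;\mathcal F_2)$. Let $\eta\to0$ and $K_j^+\downarrow K_j$.
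\end{proof}

\section{Concluding argument by summation over scales}\label{sec:conclusion}

We return to lattice units. For $\gamma\in\{\pi/2,\pi\}$, let
\[
\kappa(\gamma)=\frac1{24}\Big(1+\frac\pi\gamma+\frac\pi{2\pi-\gamma}\Big),\qquad\text{so that}\quad\kappa(\pi)=\frac18,\quad\kappa(\pi/2)=\frac{11}{72}.
\]
Let $F_1,F_2$ be finite unions of edges of the plane or of a cylinder, meeting in a set $\cZ$ of $m\ge1$ points. Assume that, for a constant $A_0$:
\begin{itemize}
\item $F_1$ has diameter at most $A_0\ell$;
\item the discs $B(z,\ell/A_0)$, $z\in\cZ$, are disjoint and embedded, and in each of them $F_1$ and $F_2$ are two radii at angle $\gamma$;
\item $\dist(y,F_1)+\dist(y,F_2)\ge\dist(y,\cZ)/A_0$ for every $y$.
\end{itemize}

\begin{prop}\label{prop:contact}
For fixed $m$ and $A_0$, uniformly in these sets and in the cylinder,
\[
I(a_{F_1};a_{F_2})=(m\kappa(\gamma)+o(1))\log\ell .
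\]
\end{prop}

We start with the computation in the continuum.

\begin{lemma}\label{lem:gauss}
\textup{(a)} Let $K_1,K_2$ be the sectors of $\{1\le|y|\le R\}$ of half-angle $2\eps$ around two rays at angle $\gamma$, and let $D=B(0,MR)$ with $M\ge2$. Then $\frac12\mathfrak m_D(K_1,K_2)\le q_\eps\log R+C_M$, where $q_\eps\to\kappa(\gamma)$ as $\eps\to0$.

\textup{(b)} Consider the parts of the two rays in $\{2\le|y|\le R/2\}$. One can choose finitely many averaged increments of the whole-plane free field along each of them, so that the two families have mutual information at least $(\kappa(\gamma)-o(1))\log R$ as $R\to\infty$.
\end{lemma}

\begin{proof}
(a) The loop measure is $\int dz\int\frac{dt}t\,p_t(z,z)\mathbf P^t_{z,z}$, where $p_t$ is the heat kernel and $\mathbf P^t_{z,z}$ is the law of the Brownian bridge. Put
\[
q_\eps=\int p_t(z,z)\,\mathbf P_{z,z}^t(\text{the bridge meets both infinite sectors})\,dz .
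\]
This is finite, and independent of $t$ by scaling. Durations in $[1,R^2]$ contribute at most $2q_\eps\log R$ to the loop mass. Shorter durations contribute $O(1)$, by Gaussian tails. Longer ones contribute $O(|D|/R^2)=O(M^2)$.

As $\eps\to0$, $q_\eps$ decreases to the corresponding quantity $q_0$ for two rays. By inclusion--exclusion, $q_0$ is an alternating sum of heat traces of wedges, in which the area and boundary terms cancel. The constant term for a wedge of angle $\alpha\le2\pi$ is $k(\alpha)=(\pi^2-\alpha^2)/(24\pi\alpha)$ \cite{BS}. Hence
\[
q_0=k(\gamma)+k(2\pi-\gamma)-2k(2\pi)=\kappa(\gamma).
\]

(b) For $t>0$ and $\alpha\in\{0,\gamma\}$, consider the jointly stationary Gaussian sequences
\[
U^\alpha_n=\frac1t\int_{nt}^{(n+1)t}\big(\Gamma(e^{s+t+i\alpha})-\Gamma(e^{s+i\alpha})\big)\,ds .
\]
In the variable $s$, the covariance between rays at angle $\alpha$ has Fourier transform $S_\alpha(k)=\beta\cosh(k(\pi-\alpha))/(2k\sinh\pi k)$. At frequency $tk$, the cross-spectral density of $U^0$ and $U^\alpha$ is a common factor times
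\[
\sum_{j\in\Z}\frac{S_\alpha(k+2\pi j/t)}{(k+2\pi j/t)^2}.
\]
The ratio $\varrho_t(k)$ of these sums for $\alpha=\gamma$ and $\alpha=0$ tends to $S_\gamma(k)/S_0(k)$ as $t\to0$. By Szeg\H o's theorem, applied to $U^0$ and $U^0\pm U^\gamma$, the mutual information per unit length in $s$ is $-\frac1{4\pi}\int_{-\pi/t}^{\pi/t}\log(1-\varrho_t^2)\,dk$. By Fatou's lemma, its lower limit as $t\to0$ is at least
\[
\frac1{2\pi}\int_0^\infty\log\frac{\cosh^2\pi k}{\sinh\gamma k\,\sinh(2\pi-\gamma)k}\,dk
=\frac1{2\pi}\Big(\frac\pi{12}+\frac{\pi^2}{12\gamma}+\frac{\pi^2}{12(2\pi-\gamma)}\Big)=\kappa(\gamma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contact}]
Only finitely many increments are involved, so we may work in a very large flat domain or a very long flat cylinder. We choose small $\eps,\eta>0$, then a large $R$, and finally a large $r_*$. Constants may now depend on $m$ and $A_0$. They depend on $\eps$ or $\eta$ only when this is indicated.

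Put $r_k=\ell R^{-k}/A_0$, and let $n$ be the last index with $r_n\ge r_*$. Thus $n\log R=\log\ell+O(1)$. The \emph{circles} are those of radii $r_1,\dots,r_{n-1}$ around the points of $\cZ$. The \emph{cells} are the annuli $\{r_{k+1}<|y-z|<r_k\}$, for $1\le k<n$, and one outer cell.

\textbf{Step 0: The lower bound.}
In each annular cell $J$, keep the increments $a_{j,J}$ of $F_j$ at distances in $[2r_{k+1},r_k/2]$ from the centre. By Lemma~\ref{lem:info}, the configurations in $B(z,r_k/2)$ and outside $B(z,2r_k)$ have bounded mutual information. The chain rule gives $H((a_{j,J})_J)\ge\sum_JH(a_{j,J})-Cn$. By subadditivity of the joint entropy,
\[
I(a_{F_1};a_{F_2})\ge\sum_JI(a_{1,J};a_{2,J})-Cn .
\]
The second bound of Lemma~\ref{lem:cov} allows averages along segments to be approximated in $L^2$ by smooth averages. So Theorem~\ref{thm:plane} applies to the variables of Lemma~\ref{lem:gauss}(b). By \eqref{eq:tv} and lower semicontinuity, all but boundedly many terms of the sum are at least $(\kappa(\gamma)-\eta)\log R$. This proves the lower bound.

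\textbf{Step 1: Thickening the observations.}
Let $V_j$ be the union over $z\in\cZ$ of the wedges
\[
\{y:\ r_n\le|y-z|\le\ell/A_0,\ \dist(y,F_j)\le\eps|y-z|\}.
\]
For each point $x$ where $F_j$ meets a circle of radius $r_k$, let $B_x=B(x,r_k/10)$ and $b_x=B(x,3\eps r_k)$. Let $T_j$ consist of $\Xi_{V_j}$ and of the spins on $F_j$ outside all the discs $B_x$ and $B(z,2r_n)$.

The increments in the discs $B(z,2r_n)$ have bounded entropy. To recover those in $B_x$ from $T_j$, we need two kinds of coins. The coins of dual clusters contained in $V_j$ are either known from $T_j$ or independent of all the other data. The remaining coins belong to clusters of $\Xi_{V_j}$ joining $F_j\cap B_x$ to $\partial V_j$. Their mean number is at most $C_\eps$, by Lemma~\ref{lem:N}. Hence
\begin{equation}\label{eq:thick}
I(a_{F_1};a_{F_2})\le I(T_1;T_2)+C_\eps n+O(1).
\end{equation}

\textbf{Step 2: Cutting at a random set of circles.}
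For $x\in F_j$ as above, let $\tau_x=\Xi_{V_j\cap B_x\setminus b_x}$. Let $G_x$, the \emph{gap}, consist of the variables of $\Xi_{V_j\cap b_x}$ that are not in $\tau_x$. Call a circle \emph{good} if both of its points $x$ satisfy
\[
\iota(G_x;\Sigma_{B_x^c}\mid\tau_x)\le1 .
\]
If a law is within total variation distance $v$ of a product measure, its information density exceeds $1$ with probability $O(v)$. By Lemma~\ref{lem:cond}, each circle is therefore good with probability at least $1-C\eps^b$.

Fix for the moment a deterministic set $S$ of circles. It divides the cells into \emph{blocks} $J$. We write $x\in S$ for the points $x$ on these circles. The variable $T_j$ splits into the gaps $G_x$, $x\in S\cap F_j$, and one part $T_{j,J}$ for each block. We claim that
\begin{equation}\label{eq:split}
\log p(T_1,T_2)\le\sum_J\log p(T_{1,J},T_{2,J})+\sum_{x\in S}\log p(G_x\mid\tau_x,\Sigma_{B_x^c})+Q+\cE_S,
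\end{equation}
where $\cE_S$ is a remainder, and $Q\ge0$ does not depend on $S$ and satisfies $\E Q\le C_\eps n$.

To see this, factor $p(T_1,T_2)$ into the law of the block parts and the conditional law of the gaps. The block parts are determined by the $\tau_x$ and by $\Sigma$ outside the discs $B_x$, $x\in S$. Conditioning the gaps on these larger data costs a remainder. By the Markov property, it produces the second sum in \eqref{eq:split}.

Next, the block parts avoid the collars $\{\,||y-z|-r_k|<\eps r_k\}$ of the circles in $S$. The restrictions of $\Sigma$ to the components left by these collars form a Markov field on a tree. The logarithm of their joint density, relative to the product of the marginals, is therefore the sum over $S$ of the information densities between the two sides of each collar. Passing to the block parts costs a remainder. Let $Q$ be the sum of the positive parts of these information densities over all circles. Lemma~\ref{lem:info} gives $\E Q\le C_\eps n$, which proves \eqref{eq:split}.

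Let $N\le mn$ be the number of circles, and define the sub-probabilities
\[
q_j=2^{-N}\sum_S\ \prod_Jp(T_{j,J})\prod_{x\in S\cap F_j}p(G_x\mid\tau_x).
\]
Gibbs' inequality gives $I(T_1;T_2)\le\E\log\big(p(T_1,T_2)/(q_1q_2)\big)$. We now use \eqref{eq:split}, and bound each $q_j$ below by a single term, with $S$ equal to the \emph{random} set of good circles. By Jensen's inequality and a sum over the $2^N$ possible sets, $\E\cE_S\le CN$ for any random $S$. Each gap contributes at most $1$, by the definition of a good circle. Writing $\iota_J=\iota(T_{1,J};T_{2,J})$, we obtain
\begin{equation}\label{eq:blocks}
I(T_1;T_2)\le\E\sum_{J\text{ block of }S}\iota_J+C_\eps n .
\end{equation}

\textbf{Step 3: Blocks made of one annular cell.}
Fix the cell $J$ between radii $r_{k+1}$ and $r_k$. By \eqref{eq:tv}, there is $M=M(\eta)$ such that the law $p$ of $(T_{1,J},T_{2,J})$ is within $\eta^2$ of its law $p'$ in a flat approximation of $B(z,Mr_k)$. We take $R\ge M$. Let $I'$ be the mutual information under $p'$. For large $r_*$, the upper bound in the proof of Theorem~\ref{thm:loops} and Lemma~\ref{lem:gauss}(a) give $I'\le q_\eps\log R+C_\eta$.

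The event $\{p>(1+\eta)p'\}$ has probability at most $2\eta$ under $p$. Outside it, $\iota_J$ is at most the information density of $p'$, plus $\log2$, plus a remainder. Moreover $\|\iota_J^+\|_2\le C\log R$, by Lemma~\ref{lem:info}. Therefore
\begin{equation}\label{eq:single}
\E\iota_J^+\le\big((1+\eta)q_\eps+C\sqrt\eta\big)\log R+C_\eta .
\end{equation}

\textbf{Step 4: The other blocks.}
For any block $J$, apply Lemma~\ref{lem:info} as follows. Let $K_1$ be the part of $V_1\cup F_1$ in $\overline J$. Let $K_2$ be the union of $V_2\cup F_2$ and of the points $y$ with $\dist(y,K_1)\ge\dist(y,\cZ)/10$. All the discs involved belong to one fixed family of standard discs, whose radii are comparable to their distance from $\cZ$. This family has boundedly many members per dyadic scale. Hence
\[
\iota_J\le\sum_{\text{cells }\cC\subset J}W_\cC+\cE_J ,
\]
where $W_\cC\ge1$ does not depend on $J$ and $\|W_\cC\|_2\le C\log R$, uniformly in $\eps$.

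At most $mn+j^m$ possible blocks have $j$ cells. Writing $|J|$ for the number of cells, the sum of $(\cE_J-|J|)^+$ over all possible blocks thus has mean $O(n)$. An annular cell belongs to a larger block with probability at most $C\eps^b$. By Cauchy--Schwarz, the blocks not treated in Step~3 contribute at most
\[
C\eps^{b/2}n\log R+C\log R+Cn
\]
to \eqref{eq:blocks}. Combining this with \eqref{eq:thick} and \eqref{eq:single},
\[
\limsup_{\ell\to\infty}\frac{I(a_{F_1};a_{F_2})}{m\log\ell}\le(1+\eta)q_\eps+C\sqrt\eta+C\eps^{b/2}+\frac{C_{\eps,\eta}}{\log R}.
\]
Let $R\to\infty$, and then $\eps,\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
By symmetry we may assume $\ell\le L/2$. Apply Proposition~\ref{prop:contact} to complementary arcs of a row of the cylinder, with $m=2$ and $\gamma=\pi$. This gives $I(\ell,L)=(\frac14+o(1))\log\ell$. The chord length lies between $2\ell/\pi$ and $\ell$.
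\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corner}]
Let $H_\ell$ be the entropy of a segment of length $\ell$. By subadditivity, $H_\ell/\ell$ has a limit $s$. Proposition~\ref{prop:contact} gives $2H_\ell-H_{2\ell}=(\frac18+o(1))\log\ell$. Hence
\[
H_\ell-s\ell=\sum_{k\ge0}2^{-k-1}\big(2H_{2^k\ell}-H_{2^{k+1}\ell}\big)=\big(\tfrac18+o(1)\big)\log\ell .
\]
Let $S_1,\dots,S_m$ be the sides of $\ell P$ in cyclic order. The chain rule reads
\[
H(a_{\partial(\ell P)})=\sum_{j=1}^mH(a_{S_j})-\sum_{j=2}^mI(a_{S_j};a_{S_1\cup\dots\cup S_{j-1}}).
\]
Each corner is a contact point in exactly one term of the second sum. By Proposition~\ref{prop:contact}, the coefficient of $\log\ell$ is $m(\frac18-\frac{11}{72})+o(1)=-\frac m{36}+o(1)$.
\end{proof}

\end{document}
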